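\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{lemma}{section}
\numberwithin{equation}{section}

\newcommand{\D}{\partial}
\renewcommand{\H}{\mathcal H}
\newcommand{\dH}{\dot{\mathcal H}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\bd}{\mathbf d}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Two dimensional gravity waves of arbitrarily small amplitude can break}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This article is concerned with two dimensional gravity waves on deep water. We construct smooth finite energy solutions which converge to still water as $t\to-\infty$, uniformly with all derivatives, and whose free surface at $t=0$ has turned through an arbitrarily large angle.

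As a consequence, the Cauchy problem for graphs breaks down in finite time for data which are arbitrarily small in the energy space, in the scale invariant Sobolev space, and in $W^{N,p}$ for any given $N$ and $p>2$. Data of pointwise size $\epsilon$ can break within the cubic time $O(\epsilon^{-2})$. The proof superposes many weakly nonlinear wave trains, each of which focuses on top of all the previous ones.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study the motion of an infinitely deep, incompressible and irrotational fluid in two dimensions, with gravity and without surface tension. Two regimes of this problem are well understood. Small localized waves disperse, and exist for all time. Suitably prepared large waves break, in the sense that the surface ceases to be a graph. Our aim is to show that a wave which is as small as we please, uniformly and with any number of derivatives, can also break.

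In a wave tank this is achieved by dispersive focusing: short waves are sent out first, and longer, faster ones catch up with them. However, a single focusing train leaves the perturbative regime well before it overturns. We use instead a large number of trains, with widely separated wavelengths, all of which remain weakly nonlinear. Each train perceives the longer ones only as a tilted and slowly strained surface, and adds a small angle to the tilt. To make this rigorous we need:
\begin{enumerate}
\item equations for perturbations which do not see the slope of the background,
\item cubic energy estimates for these equations, with no restriction on the slope, and
\item a description of a focusing train which is valid on a curved background, uniformly up to $t=-\infty$.
\end{enumerate}

\subsection{A brief history}
Local well-posedness for large data, graphs or not, is due to Wu~\cite{Wu97}. For small localized data, almost global existence was proved in \cite{Wu09} and global existence by Ionescu-Pusateri~\cite{IP} and Alazard-Delort~\cite{AD}; see also \cite{IT,AIT2}. Without localization, Hunter-Ifrim-Tataru~\cite{HIT} obtained cubic lifespan bounds. Our starting point is the work of Ai-Ifrim-Tataru~\cite{AIT}, who showed that as long as the slope is small, the growth of Sobolev norms is controlled by the square of a single H\"older type norm. Longer lifespans were obtained in \cite{BFP,Wu20}, and global solutions for nonlocalized data in three dimensions in \cite{IPT}. The result of \cite{Wu20} allows steep surfaces, provided that they are steep only at large scales.

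Breaking was first proved by Castro-C\'ordoba-Fefferman-Gancedo-L\'opez-Fern\'andez~\cite{CCFGL}, and splash singularities were constructed in \cite{CCFGG,CS}. These arguments start from the final configuration and solve backward for a short time, so the data are large. For small data, we know only of results in which the slope remains small, such as the study of rogue waves in \cite{BGMS} and the growth of Sobolev norms with constant vorticity in \cite{LMMT}. To our knowledge, no solution was known to pass from the small amplitude regime to an overturned state.

Several of the ideas used below have earlier sources. For breaking by focusing in experiments see \cite{RM}, and for dispersive focusing in model equations see \cite{BS}. The modulation of short waves by long ones goes back to \cite{LHS,Wh}. Solving from $t=-\infty$ with a logarithmic phase correction follows Ozawa~\cite{Oz}. Accumulating small contributions over many scales is familiar from ill-posedness in borderline spaces, as in \cite{BL}. Our energy correction is a variable coefficient version of the one in \cite{HIT}, and the use of the good unknown together with a Nash-Moser scheme is as in \cite{La}.

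\subsection{Water waves in holomorphic coordinates}
We use the formulation of \cite{HIT,AIT}. A function of $\alpha\in\mathbb R$ is called holomorphic if its Fourier transform is supported in $(-\infty,0]$, and $P$ is the projection onto such functions. The surface is parametrized by $Z=\alpha+W$, the trace of a conformal map from the lower half-plane, and $Q$ is the complex potential. With
\[
R=\frac{Q_\alpha}{Z_\alpha},\qquad J=|Z_\alpha|^2,\qquad F=P\Big[\frac{Q_\alpha-\bar Q_\alpha}{J}\Big],
\]
the holomorphic pair $u=(W,Q)$ solves
\begin{equation}\label{ww}
\left\{
\begin{aligned}
&W_t+F(1+W_\alpha)=0\\
&Q_t+FQ_\alpha-iW+P[|R|^2]=0 .
\end{aligned}\right.
\end{equation}
Here $\bar R$ is the velocity on the surface, and $\arg Z_\alpha$, taken continuous and vanishing at infinity, is the angle of the tangent.

\subsection{Function spaces}
We use the spaces $\H^s$ with norm
\[
\|(w,r)\|_s=\|\la D\ra^s(w,r)\|_{L^2\times\dot H^{1/2}},
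\]
and their homogeneous versions $\dH^s$. The second component is always taken modulo constants. For $(W,Q)$, the energy space is $\H^0$, and $\dH^{3/2}$ is invariant under the scaling
\begin{equation}\label{scaling}
(W,Q)(t,\alpha)\to(\lambda^{-1}W,\lambda^{-3/2}Q)(\lambda^{1/2}t,\lambda\alpha).
\end{equation}

\subsection{The main results}

\begin{theorem}\label{t:main}
Let $\Theta>0$ and $\epsilon_0>0$. There exists a solution $(W,Q)$ of \eqref{ww} on $(-\infty,0]$, smooth in time with values in every $\H^s$, with the following properties:

(i) Regular surface: $Z(t,\cdot)$ extends to a conformal map of the lower half-plane, and $|Z(t,\alpha)-Z(t,\alpha')|\gtrsim|\alpha-\alpha'|$ uniformly in $t$.

(ii) Smallness in the past: $\limsup_{t\to-\infty}\|(W,Q)(t)\|_{\H^{3/2}}\le\epsilon_0$, and
\begin{equation}\label{decay}
\|(W,R)(t)\|_{W^{N,p}}\le C_N|t|^{\frac1p-\frac12},\qquad t\le-1,\quad N\ge0,\quad 2\le p\le\infty.
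\end{equation}

(iii) Overturning: $\sup_\alpha\arg Z_\alpha(0,\alpha)\ge\Theta$.
\end{theorem}

Thus the surface may be rolled up into a spiral with any number of turns. Reversing time, we also obtain global solutions which start from such a spiral and relax to still water. For the Cauchy problem we have the following consequence.

\begin{theorem}\label{t:break}
Let $N\ge1$, $2<p\le\infty$ and $\epsilon,\epsilon_0\in(0,1)$. There exist smooth finite energy data, with surface $y=\eta(x)$ and surface velocity $\mathbf v(x)$, such that
\[
\|\eta\|_{W^{N,p}}+\|\mathbf v\|_{W^{N,p}}\le\epsilon,\qquad \|(W,Q)\|_{\H^{3/2}}\le\epsilon_0,
\]
and for which the surface is a smooth graph on a finite interval $[0,T)$, with
\[
\lim_{t\to T}\|\eta_x(t)\|_{L^\infty}=\infty .
\]
If $p=\infty$ one can take $T\le C(N,\epsilon_0)\,\epsilon^{-2}$.
\end{theorem}

In particular the small data global theorems cannot be extended to data which are only small in $W^{N,p}$ with $p>2$, and the smallness of the slope, which is part of the continuation criterion in \cite{AIT}, does not propagate.

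\begin{remark}
The case $p=2$, $N$ large is not settled here. By \eqref{scaling} our data can be made small either in $\dH^0\cap\dH^{3/2}$ or in $\dH^{3/2}\cap\dH^N$, but we cannot achieve both at once. Also, the breakdown in Theorem~\ref{t:break} is the loss of the graph property. The surface remains a smooth embedded curve up to that time, and the overhang forms at a very small scale.
\end{remark}

\subsection{The structure of the paper}
In Section~\ref{s:pert} we derive the equations for a perturbation of a given wave. Section~\ref{s:lin} contains the linear estimates. In Section~\ref{s:exact} we show that an approximate solution with error $|t|^{-5/2+}$ is close to an exact one. Approximate wave trains are constructed in Section~\ref{s:trains}. In Section~\ref{s:step} we add a short train to a given solution, and in Section~\ref{s:end} we iterate this step.

\section{Perturbations of a given wave}\label{s:pert}

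\subsection{The linearized equation}
Let $u=(W,Q)$ be a holomorphic pair, not necessarily a solution, with $Z_\alpha\ne0$ in the closed lower half-plane. A holomorphic function is determined by its real or its imaginary part. Hence \eqref{ww} is equivalent to $\cE(u)=0$, where
\[
\cE_1=\Im(\bar Z_\alpha Z_t+Q_\alpha),\qquad \cE_2=\Re(Q_t-RZ_t)+\tfrac12|R|^2+\Im W .
\]
We define real functions $b,\nu,c,m$ by
\begin{gather*}
X=\D_t+\frac{\bar R-Z_t}{Z_\alpha}\D_\alpha=\D_t+(b+i\nu)\D_\alpha,\qquad c=-J^{-1}\Im\big(Z_\alpha(XR-i)\big),\\
D_t=\D_t+b\D_\alpha,\qquad D_t^*=D_t+b_\alpha,\qquad m=D_t\log c-b_\alpha .
\end{gather*}
Note that $\nu=-\cE_1/J$.

For a solution, $b$ is the advection velocity. In the notation of \cite{AIT} we then have $c=(1+a)/J>0$ and $m=D_t\log(1+a)-M$. The pointwise bounds for $M$ and $D_ta$ in \cite[Section 3]{AIT} imply that for solutions
\begin{equation}\label{m-quad}
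\|m\|_{L^\infty}\lesssim\|(W_\alpha,R)\|_{C^1}^2\qquad\text{if}\quad \|W_\alpha\|_{L^\infty}\le\tfrac12,\quad \|(W_\alpha,R)\|_{H^2}\le1 .
\end{equation}
We also use the commutator bound \cite[Lemma 2.1]{AIT}
\begin{equation}\label{comm}
\||D|^s[P,g]|D|^{s'}f\|_{L^2}\lesssim\||D|^{s+s'}g\|_{BMO}\|f\|_{L^2},\qquad s,s'\ge0 .
\end{equation}

We write variations of $(W,Q)$ as $(w,Rw+r)$, and associate to them the real variables
\begin{equation}\label{real}
\rho=\Im(\bar Z_\alpha w),\quad \phi=\Re r,\qquad\text{so that}\qquad w=2iZ_\alpha P(\rho/J),\quad r=2P\phi .
\end{equation}

\begin{lemma}\label{l:lin}
With $\upsilon=\Re(w/Z_\alpha)$, the variation of $\cE$ is
\[
\delta\cE_1=D_t^*\rho-|D|\phi+(\upsilon\cE_1)_\alpha,\qquad
\delta\cE_2=D_t\phi+c\rho+\upsilon\,\D_\alpha\cE_2+\nu|D|\phi .
\]
\end{lemma}

\begin{proof}
Since $|D|\phi=-\Im r_\alpha$, we have $\delta\cE_1=\rho_t-|D|\phi+\D_\alpha\Im((R-\bar Z_t)w)$, where $R-\bar Z_t=(b-i\nu)\bar Z_\alpha$. This gives the first formula. From $\delta R=(r_\alpha+R_\alpha w)/Z_\alpha$ we get $\delta\cE_2=\Re(Xr+(XR-i)w)$. The choice $(w,r)=(Z_\alpha,0)$ shows that $Z_\alpha(XR-i)=\D_\alpha\cE_2-icJ$. It remains to substitute $w=Z_\alpha(\upsilon+i\rho/J)$.
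\end{proof}

\subsection{Finite perturbations}
Now let $u$ be a solution, which we call the \emph{background}. Then $D_tZ=\bar R$ and $D_tR=i-ic\bar Z_\alpha$. Given $v=(w,r)$, set $\tilde u=(W+w,Q+Rw+r)$ and $\cF(v)=\cE(\tilde u)$. Tildes will denote quantities associated to $\tilde u$. We have
\[
\tilde R=R+\varrho,\qquad \varrho=\frac{r_\alpha+R_\alpha w}{Z_\alpha+w_\alpha}.
\]
The expression $\tilde Q_t-\tilde R\tilde Z_t$ does not change if $\D_t$ is replaced by $D_t$. Expanding, we obtain the exact identities
\begin{equation}\label{F}
\begin{aligned}
\cF_1&=D_t^*\rho-|D|\phi+\Im(\bar w_\alpha D_tw),\\
\cF_2&=D_t\phi+c\rho-\Re(\varrho D_tw)+\tfrac12|\varrho|^2,
\end{aligned}
\end{equation}
as well as
\begin{equation}\label{tilde}
\tilde X=D_t+\frac{\bar\varrho-D_tw}{Z_\alpha+w_\alpha}\D_\alpha,\qquad
\tilde X\tilde R-i=-ic\bar Z_\alpha+D_t\varrho+\frac{\bar\varrho-D_tw}{Z_\alpha+w_\alpha}(R_\alpha+\varrho_\alpha).
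\end{equation}
The nonlinear part $\mathcal N(v)$ of \eqref{F} is a smooth function of $Z_\alpha$ and of
\[
\bd(v)=(w_\alpha,\ D_tw,\ r_\alpha+R_\alpha w),
\]
and it vanishes to second order at $\bd=0$.

The background enters \eqref{F}, \eqref{tilde} only through $b,c,Z_\alpha,R_\alpha$. The direction of gravity has disappeared. Indeed, let $\lambda,\mu>0$ and $\zeta\in\mathbb C\setminus\{0\}$, and let $\alpha_*$ be any function of time. The substitution
\begin{equation}\label{sym}
(t,\alpha)\to(\mu t+t_*,\ \alpha_*+\lambda\alpha),\qquad (w,r)\to(\zeta w,\ |\zeta|^2\mu^{-1}r)
\end{equation}
preserves the form of \eqref{F} and \eqref{tilde}. The new coefficients are
\[
\frac{\mu}{\lambda}(b-\dot\alpha_*),\qquad \frac{\mu^2}{\lambda}c,\qquad \frac{\lambda}{\zeta}Z_\alpha,\qquad \frac{\lambda\mu}{\bar\zeta}R_\alpha .
\]
From now on a background may have been transformed in this way.

\subsection{Notation}
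We work on half-lines $t\le-\tau_1$ with $\tau_1\ge1$, and write $\tau=|t|$. The notation $f=O(\tau^{-q})$ means that
\[
\|D_t^if\|_{H^s}\le C_{i,s}\tau^{-q}\qquad\text{for all } i,s\ge 0,
\]
where $D_t$ belongs to the background. For the pairs $(w,r)$, $(\rho,\phi)$ and $\cF$ we use $\H^s$ instead of $H^s$. We write $O_\infty$ when the norms are $C^s$. An exponent $-q+$ means that the bound holds with $-q+\gamma$ for each $\gamma>0$. By \eqref{comm}, $P$ preserves the classes $O(\tau^{-q})$ when $b_\alpha=O_\infty(1)$.

\section{Bounds for the linearized equation}\label{s:lin}

Here $b$ and $c>0$ are given functions, $m=D_t\log c-b_\alpha$, and $y=(\rho,\phi)$ solves
\begin{equation}\label{lin}
D_t^*\rho-|D|\phi=f_1,\qquad D_t\phi+c\rho=f_2 .
\end{equation}
The holomorphic functions $\sigma=2iP\rho$ and $r=2P\phi$ satisfy
\begin{equation}\label{lin-h}
\begin{aligned}
D_t^*\sigma+r_\alpha&=G_1:=2iPf_1-2i\D_\alpha[P,b]\rho,\\
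D_tr-ic\sigma&=G_2:=2Pf_2-2[P,b]\phi_\alpha-2[P,c]\rho .
\end{aligned}
\end{equation}

\subsection{Energy corrections}
For $f=0$, the energy $E=\int c\rho^2+\phi|D|\phi\,d\alpha$ satisfies
\begin{equation}\label{en}
\frac{dE}{dt}=\int mc\rho^2\,d\alpha+\Im\int b\,r_\alpha^2\,d\alpha,\qquad
\Big|\int b\,r_\alpha^2\,d\alpha\Big|\lesssim\|b_\alpha\|_{L^\infty}\|y\|_0^2,
\end{equation}
where the inequality follows from \eqref{comm}. For a dispersing wave $b_\alpha$ decays only like $\tau^{-1/2}$, so the last term has to be corrected.

A \emph{correction of size $\mathsf k$} is a time dependent symmetric bilinear form $K$ with
\[
|K(y_1,y_2)|\le\mathsf k\,\|y_1\|_0\|y_2\|_{-2}.
\]
Differentiating along \eqref{lin} with $f=0$, we define the quadratic forms
\[
\dot K=\frac{d}{dt}K(y,y),\qquad \cB[b,c;K]=\Im\int b\,r_\alpha^2\,d\alpha+\dot K .
\]

\begin{lemma}\label{l:K}
a) If $(b,c)$ is changed by $(b',c')$, then $\dot K$ changes by at most
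\[
C\mathsf k\,(\|b'\|_{C^{3/5}}+\|c'\|_{L^\infty})\|y\|_0^2 .
\]

b) Given functions $\beta$ and $\omega$, the form
\[
K_\beta(y,y)=\Im\int\tfrac i2\omega\beta\,\sigma^2+\beta\,r_\alpha\sigma\,d\alpha
\]
is a correction of size $C\|(\beta,\omega\beta)\|_{C^8}$. Further, $|\Im\int\beta r_\alpha^2\,d\alpha+\dot K_\beta|$ is at most $C\|y\|_0^2$ times
\[
\|(\beta,\omega\beta)\|_{C^8}\|(b_\alpha,c_\alpha)\|_{C^8}+\|D_t\beta-i\omega\beta\|_{C^8}+\|D_t(\omega\beta)-c\beta_\alpha\|_{C^8}.
\]
\end{lemma}

\begin{proof}
a) The change is $-2K\big(y,((b'\rho)_\alpha,\,b'\phi_\alpha+c'\rho)\big)$, and multiplication by a $C^{3/5}$ function is bounded in $H^{-1/2}$.

b) If $g_1,g_2$ are holomorphic, then in $\int\kappa g_1g_2\,d\alpha$ the frequency of $\kappa$ dominates the other two. Hence
\begin{equation}\label{hankel}
\Big|\int\kappa g_1g_2\,d\alpha\Big|\lesssim\|\kappa\|_{C^8}\|g_1\|_{H^{-3}}\|g_2\|_{H^{-3}},
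\end{equation}
which gives the size. Next we use the identity
\[
\frac d{dt}\int\kappa g_1g_2=\int(D_t\kappa-b_\alpha\kappa)g_1g_2+\kappa(g_2D_t^*g_1+g_1D_t^*g_2),
\]
together with \eqref{lin-h} and $D_t^*r_\alpha=(D_tr)_\alpha$. After one integration by parts,
\[
\dot K_\beta=\Im\int-\beta r_\alpha^2+(D_t\beta-i\omega\beta)r_\alpha\sigma+\tfrac i2\big(D_t(\omega\beta)-c\beta_\alpha\big)\sigma^2\,d\alpha+\dots
\]
The omitted terms contain one of the factors $b_\alpha$, $c_\alpha$, $G_1$, $\D_\alpha G_2$. For the first two we use \eqref{hankel}. For the others, \eqref{comm} gives $\|G_1\|_{H^1}+\|\D_\alpha G_2\|_{L^2}\lesssim\|(b_\alpha,c_\alpha)\|_{C^2}\|y\|_0$.
\end{proof}

\subsection{Solving from infinity}
We say that $(b,c)$ satisfies (H) if, for some function $n(t)\ge\tau^{-5/4}$ with $\int n\,dt\le C$,
\begin{itemize}
\item[(H1)] $b_\alpha$, $c$ and $c^{-1}$ are $O_\infty(1)$;
\item[(H2)] $\|m\|_{C^s}\le C_sn(t)$ for all $s$;
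\item[(H3)] there is a correction $K$ of bounded size with $|K(y,y)|\le\frac14E$ and
\[
|\cB[b,c;K]|\le\Big(\frac1{4\tau}+Cn\Big)E .
\]
\end{itemize}

\begin{proposition}\label{p:lin}
Let $(b,c)$ satisfy (H). Consider \eqref{lin} with coefficients $(b+b',c+c')$, and assume that $\mathsf e_s(t)=\|(b',c',D_tc')\|_{C^s}$ is finite for all $s$, with $\tau^{5/4}\mathsf e_{10}$ sufficiently small. If $\|f\|_s\lesssim_s\tau^{-q}$ with $q>2$, then there is a unique solution with $\|y\|_0=o(\tau^{-1/2})$. It satisfies
\begin{align}
\|y(t)\|_0&\lesssim\int_{-\infty}^t|t'/t|^{1/2}\|f(t')\|_0\,dt',\label{low}\\
\|y(t)\|_j&\lesssim_j\mathcal G_j(t)+\int_{-\infty}^t\big(\mathcal G_j+\|f\|_j+\mathsf e_{j+3}\|f\|_1\big)\,dt',\label{high}
\end{align}
where $\mathcal G_1=\|y\|_0$, and $\mathcal G_j=\|y\|_0+\mathsf e_{j+3}\|y\|_1$ for $j\ge2$.
\end{proposition}

\begin{proof}
We keep the notation $b,c,m$ for the perturbed coefficients. By \eqref{en} and Lemma~\ref{l:K}(a), the perturbation changes $m$ and $\cB$ by integrable amounts. Hence $E+K\ge E/2$ and
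\[
\frac d{dt}(E+K)\le\Big(\frac1\tau+Cn\Big)(E+K)+C\|f\|_0E^{1/2}.
\]
This gives \eqref{low} and uniqueness.

For the higher norms we use the vector field $V=c\D_\alpha$, which satisfies $[D_t,V]=mV$. With $\varsigma=c\sigma$, the system \eqref{lin-h} reads
\[
D_t\varsigma=m\varsigma-Vr+cG_1,\qquad D_tr=i\varsigma+G_2 .
\]
Consider
\[
E_j=\int c^{-1}|V^j\varsigma|^2+\Re\big(i(V^jr)_\alpha\overline{V^jr}\big)\,d\alpha .
\]
In $dE_j/dt$ the principal terms cancel. Each remaining term contains $V^jG$ or a derivative of $m$.

By \eqref{comm}, the commutators in $G$ are bounded in $\H^j$ by $C(1+\mathsf e_{j+2})\|y\|_0$. The same lemma controls the antiholomorphic part of $V^jr$. Thus $E_j$ is equivalent to $\|y\|_j^2$ modulo $C\mathcal G_j^2$. By the Leibniz rule and interpolation,
\[
\frac{dE_j}{dt}\lesssim\|y\|_j\big(n\|y\|_j+\mathcal G_j+\|f\|_j+\mathsf e_{j+3}\|f\|_1\big)+\mathcal G_j\big(\mathcal G_j+\|f\|_j+\mathsf e_{j+3}\|f\|_1\big).
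\]
Since $n$ is integrable, Gronwall's inequality gives \eqref{high}. For existence we solve with zero data at time $-T$ and let $T\to\infty$.
\end{proof}

If $b'=c'=0$, then \eqref{high} loses only one power of $\tau$ compared with \eqref{low}, no matter how large $j$ is. Interpolating, and recovering time derivatives from the equation, we obtain
\begin{equation}\label{gain}
f=O(\tau^{-q+}),\quad q>2\qquad\Longrightarrow\qquad y=O(\tau^{1-q+}).
\end{equation}

\section{From approximate to exact solutions}\label{s:exact}

\begin{proposition}\label{p:exact}
Consider a sequence of backgrounds, of times $\tau_1$ and of perturbations $v=(w,r)$. Assume that, uniformly along the sequence:

(i) $Z_\alpha^{\pm1}$, $c^{\pm1}$, $b_\alpha$, $R_\alpha$, $w$, $r_\alpha$ are $O_\infty(1)$, and $|w_\alpha|\le\frac14|Z_\alpha|$;

(ii) $(\tilde b,\tilde c)$ satisfies (H);

(iii) $\cF(v)=O(\tau^{-5/2+})$.

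\noindent Assume also that $\sup_t\tau^{9/4}\|D_t^i\cF(v)\|_s\to0$ for all $i,s$. Then, far enough along the sequence, there is a holomorphic $e$ with
\[
\cF(v+e)=0,\qquad e=O(\tau^{-3/2+})\ \text{ uniformly},\qquad \sup_t\tau^{5/4}\|D_t^ie\|_s\to0\ \text{ for all } i,s.
\]
Moreover, if $v'-v=O(\tau^{-3/2+})$ and $\cF(v')=O(\tau^{-N})$ for large $\tau$, with $N\ge3$, then $v'-(v+e)=O(\tau^{1-N+})$.
\end{proposition}

\begin{proof}
By Lemma~\ref{l:lin}, $\cF'(v)h$ has two parts. The first is the operator \eqref{lin} with coefficients $(\tilde b,\tilde c)$, applied to the real variables \eqref{real} of $h$ relative to $\tilde u$. The second is an error which is bilinear in $\cF(v)$ and $h$. Let $G(v)$ be the inverse of the first part, given by Proposition~\ref{p:lin}. The passage between $h$ and its real variables preserves all our classes.

\emph{1) Improving the error.} Set $v_0=v$ and $v_{l+1}=v_l+h_l$, where $h_l=-G(v)\cF(v_l)$. Suppose that $v_l-v=O(\tau^{-3/2+})$ and $\cF(v_l)=O(\tau^{-q+})$ with $q\ge5/2$. Then $h_l=O(\tau^{1-q+})$ by \eqref{gain}. In $\cF(v_{l+1})$ the linear terms cancel, and what is left is $h_l$ times factors which are $O(\tau^{-3/2+})$. Hence $\cF(v_{l+1})=O(\tau^{-q-1/2+})$.

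It follows that $h_l=O(\tau^{-3/2-l/2+})$, uniformly. Each $h_l$ also tends to zero along the sequence, in the same norms with any slightly weaker weight. We sum the $h_l$ as in Borel's lemma, cutting off $h_l$ to $\tau\ge T_l$, where $T_l\to\infty$ depends only on the uniform bounds. This yields $v_\infty=v+O(\tau^{-3/2+})$ with $\cF(v_\infty)=O(\tau^{-N})$ for all $N$. By interpolation, both $\tau^{5/4}(v_\infty-v)$ and $\tau^N\cF(v_\infty)$ tend to zero in every norm.

\emph{2) Removing the error.} We use the Nash-Moser scheme in the form given in \cite{SR}, with the norms
\[
[h]_s=\sup_t\ \tau^s\sum_{i\le2}\|D_t^ih\|_s,\qquad [f]'_s=\sup_t\ \tau^s\sum_{i\le1}\|D_t^if\|_s .
\]
For a standard cutoff $\chi$, the operators $S_\theta=\chi(\tau/\theta)\chi(\tau D/\theta)$ preserve holomorphy and satisfy
\[
[S_\theta h]_{s'}\lesssim\theta^{s'-s}[h]_s,\qquad [h-S_\theta h]_s\lesssim\theta^{s-s'}[h]_{s'},\qquad s\le s'.
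\]
The constants are uniform, because the commutators with $D_t$ involve only $b_\alpha$ and its derivatives.

Let $f=\cF(v_\infty+e)$ and $h=-G(v_\infty+e)f$. By \eqref{tilde}, the coefficients $\tilde b,\tilde c,\tilde m$ contain at most two time derivatives of $e$. The usual product estimates, together with \eqref{low} and \eqref{high}, show that there is a fixed $d$ such that for small $[e]_{3d}$ and $[h']_{3d}$ and for $s\ge d$,
\begin{align*}
[f]'_s&\le C_s(1+[e]_{s+d}),\\
[h]_s&\le C_s\big([f]'_{s+d}+[e]_{s+d}[f]'_{2d}\big),\\
[\cF(v_\infty+e+h')]'_{2d}&\le C\big([h'-h]_{3d}+[h']_{3d}^2+[f]'_{3d}[h]_{3d}\big).
\end{align*}
Set $e_0=0$, $e_{l+1}=e_l+S_{\theta_l}h_l$ and $\theta_{l+1}=\theta_l^{3/2}$, where now $f_l,h_l$ are associated to $e_l$. We claim that for a large fixed $S$, and for $\theta_0$ large,
\[
[f_l]'_{2d}\le\theta_l^{-1},\qquad [e_l]_{S+2d}\le\theta_l^{5d}.
\]
For $l=0$ this holds by Step 1, even with $\theta_0\to\infty$ along the sequence. If it holds for $l$, then $[h_l]_d\lesssim\theta_l^{-1}$ and $[h_l]_S+[f_l]'_{S+d}\lesssim\theta_l^{5d}$. For large $S$, interpolation gives $[h_l]_{3d}+[f_l]'_{3d}\lesssim\theta_l^{-4/5}$, which also keeps $[e_l]_{3d}$ small. Hence
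\[
[f_{l+1}]'_{2d}\lesssim\theta_l^{-8/5}+\theta_l^{8d-S},\qquad [e_{l+1}]_{S+2d}\lesssim\theta_l^{7d},
\]
and the claim follows.

For any larger $S$ the same inequalities give $[e_l]_{S+2d}\le C_S\theta_l^{5d}$. By interpolation, $[h_l]_s\le C_s\theta_l^{-1/2}$ for every $s$. So $e_l$ converges in all norms, and its limit tends to zero along the sequence. Higher time derivatives are recovered from the equation.

\emph{3) The last assertion.} The exact solution also satisfies (H), up to harmless changes in the constants. The difference $h=v'-(v+e)$ solves the equation linearized at it, with source $O(\tau^{-N})$ plus quadratic terms in $h$. If $h=O(\tau^{-q+})$ with $q>1$, then uniqueness and \eqref{gain} improve $q$ to $\min\{2q-1,N-1\}$. We iterate, starting from $q=3/2$.
\end{proof}

\section{Wave trains}\label{s:trains}

\subsection{Phases and symbols}
We call a background \emph{slowly varying} if $b(t,0)=0$, if the function
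\[
g(t)=\exp\int_{-\tau_1}^tm(t',0)\,dt'
\]
is bounded above and below, and if in the region $|\alpha|\lesssim\tau$ we have, for all space-time derivatives,
\begin{equation}\label{slow}
|\D^\gamma(Z_\alpha^{\pm1},c^{\pm1})|+\tau|\D^\gamma(b_\alpha,R_\alpha)|+\tau^2|\D^\gamma c_\alpha|+\tau^3|\D^\gamma b_{\alpha\alpha}|\lesssim\tau^{-|\gamma|}.
\end{equation}
Let $\kappa=c(t,0)/g$, so that $\dot\kappa/\kappa=b_\alpha(t,0)$. We define
\[
\hat t=-\tau_1+\int_{-\tau_1}^t\sqrt g\,dt',\qquad \hat\alpha=\frac\alpha\kappa,\qquad \Phi=-\frac{\hat t^2}{4\hat\alpha},\qquad \Omega=\{|\hat t|\le\hat\alpha\le2|\hat t|\}.
\]
On still water $(\hat t,\hat\alpha)=(t,\alpha)$, and $\Phi$ is the Cauchy-Poisson phase.

We say that $f\in S^p$ if
\[
\|\D^\gamma f(t)\|_{L^2}\lesssim\tau^{\frac12-p-|\gamma|+}\qquad\text{for all }\gamma .
\]
Then $|\D^\gamma f|\lesssim\tau^{-p-|\gamma|+}$. These classes are preserved by $P$, and $S^pS^q\subset S^{p+q}$. We write $S^p_\Omega$ for the functions in $S^p$ which are supported in $\Omega$. A term $fe^{\mp in\Phi}$ with $f\in S^p$ is called an $n$-th harmonic of \emph{order} $p$, and for $n\ne0$ we require $f\in S^p_\Omega$.

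Near $\Omega$, the functions $\xi=\Phi_\alpha$ and $\omega=D_t\Phi$ have order zero and are comparable to $1$ for large $\tau$. The eikonal equation $\omega^2=c\xi$ holds exactly if $b$ and $c$ are replaced by $\alpha b_\alpha(t,0)$ and $c(t,0)$. By \eqref{slow}, the true difference $\omega^2-c\xi$ therefore has order $1$.

By nonstationary phase, $P$ changes $fe^{-in\Phi}$ by $O(\tau^{-\infty})$ when $n\ge1$. We apply $P$ to such terms without further mention.

\subsection{The equations for the harmonics}\label{s:harm}
We look for $v=v^o+v_0$. Here
\[
v^o=\sum_{n\ge1}(w_n,r_n)e^{-in\Phi}
\]
is a finite sum, whose first harmonic has order $\frac12$ and whose other harmonics have order $1$. The slow part $v_0$ is obtained by \eqref{real} from a pair $(\rho_0,\phi_0)$, and $\bd(v_0)$ has order $2$ on $\Omega$.

\emph{Linear terms.} With $\sigma=\bar Z_\alpha w$, the linear part of \eqref{F} is
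\[
\big(\Im(D_t^*\sigma+r_\alpha),\ \Re(D_tr-ic\sigma)\big).
\]
On the $n$-th harmonic its principal matrix has determinant proportional to $n^2\omega^2-nc\xi$. For $n\ge2$, an error of order $p$ can thus be removed by a correction of order $p$, leaving an error of order $p+\frac12$.

For $n=1$ the second equation can be solved for $\sigma$ in the same way. What remains is the \emph{resonant equation}. Its linear part is
\[
e^{i\Phi}\big(D_t^*c^{-1}D_t+i\D_\alpha\big)(r_1e^{-i\Phi})=\Big(\xi-\frac{\omega^2}c\Big)r_1-i\mathcal Tr_1+\dots,
\]
where
\[
\mathcal T=\frac{2\omega}cD_t-\D_\alpha+D_t^*\Big(\frac\omega c\Big).
\]
The dots denote terms which raise the order by two. Modulo such terms,
\[
\mathcal Tr_1=-\frac{g^{1/4}}{\kappa\hat\alpha}\Big(L+\frac12\Big)(g^{-1/4}r_1),\qquad L=\hat t\D_{\hat t}+\hat\alpha\D_{\hat\alpha}.
\]

\emph{Nonlinear terms.} Up to order $\frac32$ these do not involve $v_0$ or $R_\alpha$, and all derivatives fall on the phase. To compute them at a given point we may use \eqref{sym} to assume $Z_\alpha=c=\xi=\omega=1$, and replace both $D_t$ and $\D_\alpha$ by $\D_\Phi$.

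Then $\Im(\bar w_\alpha D_tw)=0$, so $r=-w$. With
\[
p=\D_\Phi w^o=p_1e^{-i\Phi}+p_2e^{-2i\Phi}+\dots,\qquad \varrho=-\frac p{1+p},
\]
the second equation becomes
\[
-\Re p+\Im w^o+\rho_0+\Re\frac{p^2}{1+p}+\frac12\Big|\frac p{1+p}\Big|^2=0 .
\]
At order $1$ this gives
\begin{equation}\label{stokes}
p_2=2p_1^2,\qquad \rho_0=-\tfrac12|p_1|^2 .
\end{equation}
At order $\frac32$ the nonlinear part of the first harmonic is $\Re(|p_1|^2p_1e^{-i\Phi})$. Its effect is to replace $\xi$ by $\xi(1+|p_1|^2)$ in the resonant equation, which is Stokes' frequency shift.

Therefore, writing $r_1=g^{1/4}|\hat t|^{-1/2}B$, the resonant equation at order $\frac32$ is
\begin{equation}\label{B}
LB=i(\mu_0+\mu_1|B|^2)B,
\end{equation}
where $\mu_0$ and $\mu_1$ are \emph{real} and of order zero.

In the same normalization, \eqref{tilde} gives $\tilde X=|1+p|^{-2}\D_\Phi$. Using also \eqref{stokes},
\[
\tilde c\tilde J=1+\Re p+\Im\frac{\D_\Phi p}{(1+p)^2(1+\bar p)}=1+|p_1|^2+O(p^3),\qquad \tilde m=\tilde D_t\log(\tilde c\tilde J)=O(p^3).
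\]
So the terms of orders $\frac12$ and $1$ in $\tilde m-m$ cancel:
\begin{equation}\label{m-cubic}
\tilde m-m\ \text{ has order }\tfrac32\text{ on }\Omega .
\end{equation}

\emph{The zero harmonic.} We have the identity
\[
2\Im(\bar w_\alpha D_tw)=D_t^*\Im(\bar w_\alpha w)+\D_\alpha\Im(\bar wD_tw).
\]
Denote the zero harmonic by $\la\cdot\ra$. Apart from $\mathcal N(v_0)$, we then have
\begin{equation}\label{mass}
\la\cF_1\ra=D_t^*\Big(\rho_0+\tfrac12\la\Im\,\bar w^o_\alpha w^o\ra\Big)+\D_\alpha j-|D|\phi_0,\qquad j=\tfrac12\la\Im\,\bar w^oD_tw^o\ra .
\end{equation}
By \eqref{stokes}, the terms of order $1$ in the first bracket cancel.

\emph{Resonant errors.} The linearization of \eqref{B} is
\[
L\dot B=i(\mu_0+\mu_1|B|^2)\dot B+2i\mu_1B\,\Re(\bar B\dot B)+f .
\]
It implies $L\Re(\bar B\dot B)=\Re(\bar Bf)$ and $\big|L|\dot B|\big|\lesssim|\Re(\bar B\dot B)|+|f|$. So its propagator grows at most like a power of $\log\tau$. This remains true if \eqref{B} holds only up to an error of order $\frac12$.

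If $f$ has positive order, we can therefore solve from $t=-\infty$ and obtain $\dot B$ of the same order. Derivatives are estimated by commuting with $\hat\alpha\D_{\hat\alpha}$.

Thus a resonant error of order $p\ge2$ is removed by changing $r_1$ at order $p-1$, and changing $p_2$ and $\rho_0$ at order $p-\frac12$ according to \eqref{stokes}. The new errors are nonresonant errors of order $p$, and errors of order $p+\frac12$. By \eqref{mass}, the new error in $\la\cF_1\ra$ is of the latter kind.

\subsection{A focusing train}
Fix a smooth function $0\le\psi\le1$, supported in $[1,2]$ and equal to $1$ on a subinterval. For $0<\delta\le1$, let $B$ solve \eqref{B} with $B=\delta\psi(\hat\alpha/\tau_1)$ at $t=-\tau_1$. Then $|B|=\delta\psi(\hat\alpha/|\hat t|)$, and $B\in S^0_\Omega$.

\begin{lemma}\label{l:train}
On a slowly varying background there exist $v^o$, with $r_1-g^{1/4}|\hat t|^{-1/2}B\in S^{3/2}_\Omega$, and $\rho_0,j_0\in S^1_\Omega$, with the following property. If $\phi_0=|D|^{-1}\D_\alpha j_0$, then
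\[
\cF(v^o+v_0)=(0,D_t\phi_0)+\mathcal N(v_0)+(\text{harmonics of order $3$ supported in }\Omega)+O(\tau^{-\infty}).
\]
The bounds depend only on the constants for the background, and not on $\delta$ or $\tau_1$.
\end{lemma}

\begin{proof}
We remove the errors in increasing order, leaving aside $D_t\phi_0$ and $\mathcal N(v_0)$. Throughout, the $n$-th harmonic only contains orders congruent to $n/2$ modulo $1$.

At order $1$ we use \eqref{stokes}. At order $\frac32$ the resonant equation holds by \eqref{B}, and we correct the third harmonic and $w_1$.

At order $2$ we correct the second and fourth harmonics, and remove $\la\cF_2\ra$ by adding an element of $S^2_\Omega$ to $\rho_0$. The bracket in \eqref{mass} has order $2$, so it contributes to $\la\cF_1\ra$ at order $3$. We take $j_0$ to be the part of $j$ of order $1$; then $\la\cF_1\ra$ has order $3$. Since $\rho_0$ and $j_0$ are supported in $\Omega$, $\bd(v_0)$ indeed has order $2$ there.

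At order $\frac52$ only the harmonics $1,3,5$ occur. We first remove the resonant error and then the others.
\end{proof}

\subsection{Wave trains on still water}
Here the background is $u=0$, so that $\cF=\cE$ and $\Phi=-t^2/4\alpha$. We now allow $\Omega$ to be any region $\{\alpha/|t|\in I\}$ with $I\subset(0,\infty)$ compact. Let $\cA^p$ be the class of functions which, for every $N$, are a finite sum of harmonics of order $p$ plus $O(\tau^{-N})$. These classes behave under products and under $P$ as the $S^p$ do.

\begin{definition}
A holomorphic pair $u=(W,Q)$, defined for large $\tau$, is a \emph{wave train} if $W,Q_\alpha\in\cA^{1/2}$, all their harmonics other than the first have order $1$, the zero harmonic of $Q_\alpha$ has order $2$, and $\cE(u)\in\cA^2$.
\end{definition}

For a wave train, the computations of Section~\ref{s:harm} show that the formula for $p_2$ in \eqref{stokes} holds modulo order $\frac32$, and that \eqref{B} holds modulo order $\frac12$. In particular $B$ is bounded. This gives \eqref{decay} for large $\tau$, as well as
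\begin{equation}\label{train-bd}
(Z_\alpha-1,\,c-1,\,b,\,R)=O_\infty(\tau^{-1/2}).
\end{equation}
In a cone $|\alpha|\le c_0\tau$ which avoids $\Omega$ only the zero harmonic is present, so there
\begin{equation}\label{cone}
|\D^\gamma(Z_\alpha-1,\,c-1,\,b,\,R)|\lesssim\tau^{-3/2-|\gamma|}.
\end{equation}

\begin{lemma}\label{l:improve}
Let $u$ be a wave train, and let $f\in\cA^p$ with $p\ge\frac52$. Then there is a holomorphic pair $h=(\delta W,\delta Q)=O(\tau^{3/2-p+})$ with
\[
\cE'(u)h-f\in\cA^{p+1/2},\qquad \delta W,\ \delta Q_\alpha\in\cA^{p-1},
\]
for which the zero harmonic of $\delta Q_\alpha$ has order $p$. The bounds are uniform for $f$ in bounded sets.

Consequently, if $\cE(u)\in\cA^3$, then for each $N$ there is a wave train $u'=u+O(\tau^{-3/2+})$ with $\cE(u')=O(\tau^{-N})$.
\end{lemma}

\begin{proof}
The resonant part of $f$, and then the nonresonant harmonics, are removed as in Section~\ref{s:harm}. For the zero harmonic we solve
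\[
\rho_t-|D|\phi=f_1,\qquad \phi_t+\rho=f_2,\qquad f_1,f_2\in S^p .
\]
Subtracting $(f_2,0)$ from $(\rho,\phi)$, we may assume that $f_2=0$. We solve from $t=-\infty$. The system conserves $\|\cdot\|_0$ and commutes with all derivatives, so $\|\D^\gamma(\rho,\phi)\|_0\lesssim\tau^{3/2-p-|\gamma|+}$. Hence $\rho\in S^{p-1}$, and $|D|\phi=\rho_t-f_1\in S^p$. The corresponding $\bd(h)$ has order $p$, so its interaction with $u$ has order $p+\frac12$.

For the last assertion we iterate with $f=-\cE(u)$. The terms which are quadratic in $h$ have order $2(p-1)\ge p+\frac12$.
\end{proof}

\section{Adding a short wave train}\label{s:step}

\subsection{The main step}
The class of solutions on which we perform the induction is the following.

\begin{definition}
A solution $u$ of \eqref{ww} on $(-\infty,0]$, smooth with values in every $\H^s$, is \emph{admissible with constant $\Gamma$} if:

(i) it has property (i) of Theorem~\ref{t:main};

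(ii) it is a wave train for large $|t|$, and $\|m\|_{C^s}\lesssim\la t\ra^{-5/4}$ for all $s$;

(iii) for large $|t|$ there is a correction $K$ of size $O(|t|^{-1/2})$ with $|\cB[b,c;K]|\le\Gamma|t|^{-1}E$;

(iv) $\limsup_{t\to-\infty}\|u(t)\|_{\dH^{3/2}}^2\le\Gamma$.

\noindent Its \emph{distortion} is
\[
\Lambda(u)=\sup|\log Z_\alpha|+\sup|\log c|+\int\|m\|_{L^\infty}\,dt .
\]
\end{definition}

Below, $C_\Lambda$ denotes constants which depend only on an upper bound for $\Lambda(u)$.

\begin{proposition}\label{p:step}
There are absolute constants $\delta_0,c_1,C_1>0$ with the following property. Let $\delta\le\delta_0$, let $u$ be admissible with constant $\Gamma$, and suppose that $\Gamma+C_\Lambda\delta^2\le\frac18$. Then for every $\alpha_0$ there is a solution $\tilde u$, admissible with constant $\Gamma+C_\Lambda\delta^2$, such that
\[
\Lambda(\tilde u)\le\Lambda(u)+C_1\delta^{7/4},\qquad
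\sup_\alpha\arg\tilde Z_\alpha(0,\alpha)\ge\arg Z_\alpha(0,\alpha_0)+c_1\delta^{7/4}.
\]
\end{proposition}

The rest of this section is devoted to the proof. The new train will have frequency $k\to\infty$. Implicit constants may depend on $u$ and $\alpha_0$, but not on $k$.

\subsection{The rescaled background}
We denote the original variables by $(t',\alpha')$. Let $\alpha_*(t')$ be the particle path defined by $\dot\alpha_*=b(t',\alpha_*)$ and $\alpha_*(0)=\alpha_0$. By \eqref{train-bd} we have $|\alpha_*|\lesssim\la t'\ra^{1/2}$. So the path eventually stays in the cone where \eqref{cone} holds, and then it converges.

We apply \eqref{sym} with
\[
t'=\mu(t+\tau_1),\qquad \alpha'=\alpha_*(t')+\frac\alpha k,\qquad \mu=(k\,c(0,\alpha_0))^{-1/2},\qquad \zeta=\frac{Z_\alpha(0,\alpha_0)}k .
\]
For $k\ge\tau_1^2$ we have $\tau\lesssim k^{1/2}\la t'\ra$, and $\tau\approx k^{1/2}|t'|$ when $|t'|\ge1$. The new coefficients have the following properties.

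\begin{itemize}
\item By \eqref{train-bd}, the functions $b_\alpha$, $R_\alpha$ and the first derivatives $\D_\alpha$, $D_t$ of $Z_\alpha$ and $c$ are
\begin{equation}\label{bg}
O_\infty(k^{-1/2}\la t'\ra^{-1/2})\subset O_\infty(k^{-1/4}\tau^{-1/2}).
\end{equation}
\item In the region $\cC=\{|\alpha|\le c_0'k\la t'\ra\}$, with $c_0'$ small, \eqref{cone} applies. There each $\D_t$ gains $k^{-1/2}\la t'\ra^{-1}$ and each $\D_\alpha$ gains $k^{-1}\la t'\ra^{-1}$. In particular \eqref{slow} holds, and $\Omega\subset\cC$ for large $k$.
\item The functions $|Z_\alpha|$, $c$, $g$, $\kappa$ and their inverses are bounded by $C_\Lambda$.
\item As $k\to\infty$, $(b,c,Z_\alpha,R_\alpha)\to(0,1,1,0)$ locally, with all derivatives.
\end{itemize}

\subsection{The approximate solution}

\begin{lemma}\label{l:app}
There are perturbations $v^k=v^o+v^s$, with $v^o$ as in Lemma~\ref{l:train}, such that:

a) $\cF(v^k)=O(\tau^{-5/2+})$ and $\bd(v^s)=O_\infty(\tau^{-3/2+})$.

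b) For fixed $k$, the pair $\tilde u$, written in the original variables, is a wave train with $\cE(\tilde u)\in\cA^3$.

c) On bounded time intervals $D_t^iv^k\to\D_t^iv^\flat$ in every $\H^s$, where $v^\flat$ is the perturbation constructed for $u=0$.

\noindent For $u=0$ the bounds are uniform in $\delta\le1$ and in large $\tau_1$.
\end{lemma}

\begin{proof}
We start with $v^o+v_0$ from Lemma~\ref{l:train}. To cancel $D_t\phi_0$ we add the pair $v_1$ associated by \eqref{real} to $(\rho_1,0)$, where $\rho_1=-c^{-1}D_t\phi_0$. This creates the linear error $(D_t^*\rho_1,0)$.

Since $\phi_0$ is the Hilbert transform of an element of $S^1_\Omega$,
\[
|\D_t^i\D_\alpha^l\phi_0|\lesssim\tau^{-i+}(\tau+|\alpha|)^{-1-l}.
\]
In $\cC$ we have $|b|\lesssim|\alpha|/\tau$, and each application of $D_t$ gains $\tau^{-1}$. So there $D_t^*\rho_1=O(\tau^{-5/2+})$. Outside $\cC$ and for bounded $t'$ it is $O(k^{-1/2}\tau^{-2+})$, which is also acceptable because then $\tau\lesssim k^{1/2}$.

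There remains the region outside $\cC$ for large $|t'|$, where the tail of $\phi_0$ meets the waves of $u$. In the original variables this tail has size $k^{-5/2+}|\alpha'|^{-1+}$, and it is $k^{-12/5}$ times a bounded family in $S^1$. Hence the part of $D_t^*\rho_1$ which is cut off to this region is $k^{-12/5}$ times a bounded family in $\cA^{5/2}$.

We remove it using Lemma~\ref{l:improve} for the wave train $u$, with $p=\frac52$. Let $v_2$ be the resulting correction, cut off to large $|t'|$ and rescaled. Rescaling multiplies the $\H^0$ norm of the error by a factor comparable to $k$. So the linear error left by $v_2$, including the one caused by the cutoff, is
\[
O(k^{-7/5}\la t'\ra^{-5/2+})\subset O(\tau^{-5/2+}).
\]

We set $v^s=v_0+v_1+v_2$, and estimate the remaining nonlinear terms. For $v_0$ and $v_1$ we use \eqref{real}, \eqref{bg} and \eqref{comm}. The bounds above give $\rho_1=O(\tau^{-3/2+})$ and $\D_\alpha\rho_1,\,D_t\rho_1=O(\tau^{-2+})$. For $v_2$ we rescale the bounds of Lemma~\ref{l:improve}, noting that in $\cC$ it consists of a zero harmonic. The outcome is
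\begin{gather*}
\bd(v_0),\ \bd(v_2)=O(\tau^{-1+})\cap O_\infty(\tau^{-3/2+}),\qquad \bd(v_1)=O(\tau^{-2+}),\\
\bd(v_2)=O_\infty(\tau^{-5/2+})\quad\text{on }\Omega .
\end{gather*}
On the other hand, $\bd(v^o)=O(\tau^{0+})\cap O_\infty(\tau^{-1/2+})$, and it is supported in $\Omega$ up to negligible errors. The interactions of $v^o$ with $v_0$ were included in Lemma~\ref{l:train}. All other products are $O(\tau^{-5/2+})$. This proves (a).

For (b), fix $k$. By \eqref{cone}, the functions $\alpha_*$, $g$ and $\kappa$ converge as $t'\to-\infty$, the last two at the rate $|t'|^{-3/2}$. Hence $\Phi+(t')^2/4\alpha'$ is a real symbol of order zero on $\Omega$, and it can be absorbed into the amplitudes. Thus all terms constructed above are sums of harmonics for the phase of still water. They have the orders required of a wave train, and each of the errors listed above has order $3$.

For (c), note that $v_2$ vanishes on bounded time intervals when $k$ is large. The other terms are obtained from symbols supported in $\Omega$ by applying $P$, $D_t$ and multiplications by the coefficients. The commutators of $D_t$ with $P$ tend to zero by \eqref{bg}. The symbols converge because the coefficients do; for the one which is obtained by integrating from $t=-\infty$ we use dominated convergence.
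\end{proof}

\begin{lemma}\label{l:H}
Let $e=O(\tau^{-3/2+})$ uniformly in $k$, and let $(\tilde b,\tilde c)$ be the coefficients for $v^k+e$. Assume that $\tilde Z_\alpha$ and $\tilde c$ stay away from zero, and that $\Gamma+C_\Lambda\delta^2\le\frac18$. Then for large $k$ the pair $(\tilde b,\tilde c)$ satisfies (H) uniformly, and
\begin{equation}\label{dm}
\tilde m-m=O_\infty(\tau^{-3/2+}).
\end{equation}
For fixed large $k$, condition (iii) of admissibility holds with the constant $\Gamma+C_\Lambda\delta^2$.
\end{lemma}

\begin{proof}
Condition (H1) is clear, and \eqref{dm} follows from \eqref{m-cubic} and Lemma~\ref{l:app}(a). So (H2) holds with
\[
n=\tau^{-5/4}+k^{-1/2}\la t'\ra^{-5/4}.
\]
By \eqref{tilde} we have $\tilde b-b=\beta+\bar\beta+b''$, where $\beta$ is the term of order $\frac12$ with phase $e^{i\Phi}$. Since $|B|\le\delta$,
\[
\|\beta\|_{C^9}+\|\tilde c-c\|_{C^9}\le C_\Lambda\delta\tau^{-1/2}+C\tau^{-1+},\qquad
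\|b''\|_{C^9}\le C_\Lambda\delta^2\tau^{-1}+C\tau^{-3/2+}.
\]
Further, $D_t\beta-i\omega\beta$ and $\beta_\alpha-i\xi\beta$ have order $\frac32$.

We use the correction $K+K_\beta$, where $K$ is the one for $u$. We cut off $K$ to $|t'|\ge t_0$ and $K_\beta$ to $\tau\ge\tau_2$, with $t_0,\tau_2$ large but independent of $k$. Then $|K+K_\beta|\le E/4$. The size of $K$ remains bounded after rescaling, because rescaling only makes the $\H^{-2}$ norm stronger relative to the $\H^0$ norm. By \eqref{en}, the regions where the cutoffs are not equal to $1$ contribute $Cn$ to $\cB$.

Elsewhere, $\cB[\tilde b,\tilde c;K+K_\beta]$ is the sum of four terms, which we compare with $E$.
\begin{enumerate}
\item The form $\cB[b,c;K]$ contributes $\Gamma\tau^{-1}+Cn$.
\item We estimate the change in $\dot K$ in the original variables. There
\[
\|\tilde b-b\|_{C^{3/5}}+\|\tilde c-c\|_{L^\infty}\lesssim k^{1/10}\tau^{-1/2},
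\]
while $K$ has size $O(|t'|^{-1/2})$. Lemma~\ref{l:K}(a) gives $Ck^{-3/20}|t'|^{-1}$, which rescales to $Ck^{-3/20}\tau^{-1}$.
\item By Lemma~\ref{l:K}(b), \eqref{bg} and the eikonal relation, $\Im\int\beta r_\alpha^2+\dot K_\beta$ contributes $(C_\Lambda\delta^2+Ck^{-1/4})\tau^{-1}+Cn$.
\item By \eqref{en}, $\Im\int(\bar\beta+b'')r_\alpha^2$ contributes $C_\Lambda\delta^2\tau^{-1}+Cn$. Here we use that $\bar\beta$ is holomorphic up to $O(\tau^{-\infty})$.
\end{enumerate}
For large $k$ the sum is at most $(\Gamma+C_\Lambda\delta^2)\tau^{-1}+Cn$. This proves (H3). For fixed $k$ we have $n=o(\tau^{-1})$, which gives the last assertion.
\end{proof}

\subsection{One train on still water}
From now on we set $\tau_1=\delta^{-3/2}$. Take $u=0$ and let $\delta\to0$. By Lemmas~\ref{l:app} and \ref{l:H}, the hypotheses of Proposition~\ref{p:exact} hold for $v^\flat$; the required smallness comes from $\tau\ge\tau_1\to\infty$. So for $\delta\le\delta_0$ we obtain an exact solution
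\[
U=(W^U,Q^U)=v^\flat+e^\flat,\qquad e^\flat=O(\tau^{-3/2+}),\qquad t\le-\tau_1,
\]
with bounds which are uniform in $\delta$.

At $t=-\tau_1$, the leading term of $W^U_\alpha$ oscillates many times, with amplitude comparable to $\delta\tau_1^{-1/2}=\delta^{7/4}$. The other terms are bounded by $C\delta^2\tau_1^{-1}+C\tau_1^{-3/2+}\lesssim\delta^2$. Hence
\begin{equation}\label{U-angle}
\sup_\alpha\arg\big(1+W^U_\alpha(-\tau_1,\alpha)\big)\ge2c_1\delta^{7/4}.
\end{equation}
In the same way, $W^U_\alpha$, $R^U$ and $c^U-1$ are bounded in $C^1$ by $C\delta\tau^{-1/2}$ for all $\tau\ge\tau_1$. By \eqref{m-quad} and \eqref{dm},
\[
\|m^U\|_{L^\infty}\lesssim\min\{\delta^2\tau^{-1},\ \tau^{-3/2+}\},
\]
and the time integral of this is $O(\delta^2|\log\delta|)$. Therefore
\begin{equation}\label{U-dist}
\Lambda(U)\le\tfrac12C_1\delta^{7/4}.
\end{equation}

\subsection{Proof of Proposition~\ref{p:step}}
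Now $\delta$ is fixed. The error $\cF(v^k)$ is not small for bounded $\tau$, so in that range we use $U$ instead.

Let $e_l=\chi(\tau/l)e^\flat$, where $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. On still water, $\cF(v^\flat+e_l)$ vanishes for $\tau\le l$. It is also $O(\tau^{-5/2+})$ uniformly in $l$, since it differs from $(1-\chi)\cF(v^\flat)$ only by terms containing $\D_t\chi\,e^\flat$ or two factors of $e^\flat$.

We replace $e_l$ by a holomorphic function with the same time support, of Schwartz class in $\alpha$, which differs from it by at most $l^{-l}$ in the norms $\|\D_t^i\cdot\|_s$ with $i,s\le l+2$. By Lemma~\ref{l:app}(c) we can then choose $k=k_l$ so large that for $\tau\le2l$ the following holds: $e_l$ and $\cF(v^k+e_l)$ differ from their counterparts on still water by at most $l^{-l}$ in the norms $\|D_t^i\cdot\|_s$ with $i,s\le l$.

The sequence $v^{k_l}+e_l$ satisfies the hypotheses of Proposition~\ref{p:exact}. Indeed, its error is $O(\tau^{-5/2+})$ uniformly, and tends to zero on bounded time intervals. The bound $|w_\alpha|\le\frac14|Z_\alpha|$ and the positivity of $\tilde c$ hold for large $\tau$ by decay, and for bounded $\tau$ by convergence to $U$. Condition (H) is given by Lemma~\ref{l:H}. We obtain exact solutions $\tilde u$ on $t'\le0$, for which
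\[
v=v^{k_l}+O(\tau^{-3/2+}),\qquad v\to U\ \text{ on bounded time intervals}.
\]
We verify that $\tilde u$ has the required properties when $l$ is large.

\emph{Angle and distortion.} The functions $\log(\tilde Z_\alpha/Z_\alpha)$, $\log(\tilde c/c)$ and $\tilde m-m$ converge to $\log(1+W^U_\alpha)$, $\log c^U$ and $m^U$, uniformly for bounded $\tau$. The first two are bounded by $C\tau^{-1/2}$ and the third by $C\tau^{-5/4}$. The two inequalities in the proposition now follow from \eqref{U-angle} and \eqref{U-dist}.

\emph{Condition (i).} We have $|w_\alpha/Z_\alpha|\le\frac13$ on the real line, and hence in the lower half-plane. On intervals of length at most $k^{1/2}$, $Z_\alpha$ is constant up to $o(1)$, which gives the lower bound for $|\tilde Z(\alpha)-\tilde Z(\alpha')|$. On longer intervals it follows from the one for $Z$, since $w$ is bounded. By the argument principle, $\tilde Z$ is conformal.

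\emph{Conditions (ii) and (iii).} By Lemma~\ref{l:app}(b) and Lemma~\ref{l:improve}, for each $N$ there is a wave train within $O(\tau^{-3/2+})$ of $v^k$ whose error is $O(\tau^{-N})$. By the last part of Proposition~\ref{p:exact}, it differs from $\tilde u$ by $O(\tau^{1-N+})$. So $\tilde u$ is a wave train. The bound for $\tilde m$ and condition (iii) are given by Lemma~\ref{l:H}.

\emph{Condition (iv).} As $t'\to-\infty$, only the leading first harmonics contribute to the $\dH^{3/2}$ norm. The new one has norm at most $C_\Lambda\delta$ and frequency comparable to $k$, while those of $u$ have bounded frequency. So the squares of the norms add. \qed

\section{Breaking}\label{s:end}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $\Lambda_0=C_1(\Theta/c_1+2)$, and let $C_{\Lambda_0}$ be the corresponding constant in Proposition~\ref{p:step}. For small $\delta$ set
\[
n_\delta=\lceil\Theta c_1^{-1}\delta^{-7/4}\rceil+1 .
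\]
Then $n_\delta C_1\delta^{7/4}\le\Lambda_0$, while
\[
\Gamma_\delta:=n_\delta C_{\Lambda_0}\delta^2\lesssim_\Theta\delta^{1/4}.
\]
We choose $\delta$ so small that $\Gamma_\delta\le\frac18$ and $\Gamma_\delta\ll\epsilon_0^2$.

Still water is admissible, with $\Gamma=\Lambda=0$. Starting from it, we apply Proposition~\ref{p:step} $n_\delta$ times, each time at a point $\alpha_0$ where $\arg Z_\alpha(0,\cdot)$ is largest. Throughout, the distortion stays below $\Lambda_0$ and the constant stays below $\Gamma_\delta$. The final solution is admissible, and its angle at $t=0$ exceeds $\Theta$.

Since this solution is a wave train, \eqref{decay} holds. Its $\dH^{3/2}$ norm is much smaller than $\epsilon_0$ as $t\to-\infty$, and its $\H^0$ norm is bounded there by conservation of energy. Finally we apply \eqref{scaling} with a large $\lambda$. This makes the $\H^0$ norm small, and preserves the $\dH^{3/2}$ norm, the angle and the form of \eqref{decay}.
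\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:break}]
Take the solution of Theorem~\ref{t:main} with $\Theta=\pi$ and with $\epsilon_0/2$ in place of $\epsilon_0$. For large $T_0$ the surface at time $-T_0$ is the graph of $\eta=\Im Z\circ(\Re Z)^{-1}$, with velocity $\mathbf v=\bar R\circ(\Re Z)^{-1}$. By \eqref{decay} and the chain rule,
\[
\|\eta\|_{W^{N,p}}+\|\mathbf v\|_{W^{N,p}}\le C_NT_0^{1/p-1/2}.
\]
This is at most $\epsilon$ if $T_0$ is large, and for $p=\infty$ it suffices to take $T_0=C(N,\epsilon_0)\epsilon^{-2}$. We use $-T_0$ as the initial time. The continuous function $\sup_\alpha|\arg Z_\alpha(t,\alpha)|$ reaches $\pi/2$ for a first time before $t=0$. Until then the surface is a smooth graph, and at that time its slope becomes infinite.
\end{proof}

\end{document}
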